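\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\pa}{\partial}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\Pb}{\overline P}
\newcommand{\Jb}{\overline J}
\newcommand{\step}[1]{\par\medskip\noindent{\em #1}\par\smallskip\noindent}

\title[Cauchy horizons and entropy bounds in spherical collapse]
{Absence of Cauchy horizons at timelike infinity and entropy bounds
in spherical collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study spherically symmetric, asymptotically flat solutions of the Einstein
equations for matter with nonnegative radial pressure and controlled tangential
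pressure. This class contains the Vlasov and Boltzmann gases and perfect fluids
with shocks. For Vlasov matter, Dafermos and Rendall showed that no Cauchy
horizon of positive radius issues from timelike infinity if the mass left
outside the black hole is small. We remove the smallness assumption, for the
whole class. For kinetic matter, and for fluids with $0\le p\le\rho/3$, we show
that no null boundary of any kind issues from timelike infinity. The proof rests
on a maximum principle which bounds a red-shift energy in terms of the Hawking
mass and the area radius, for data of any size. For solutions arising from
untrapped data, it also bounds the rest mass inside an untrapped sphere by a
multiple of its Hawking mass, and it yields versions of the entropy bounds of
't~Hooft and Bousso without any assumption on gradients.
\end{abstract}

\maketitle

\section{Introduction and main results}

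\subsection{The spherically symmetric Einstein equations}

We work in units $G=c=\hbar=1$ and write the metric in terms of an advanced time
$v$ and the area radius $r$:
\[
g=-e^{2\beta}s\,dv^2+2e^\beta\,dv\,dr+r^2g_{\mathbb S^2},
\qquad s=1-\frac{2m}{r}.
\]
Here $m(v,r)$ is the Hawking mass. A sphere is \emph{trapped} if $s<0$, and we
call it \emph{untrapped} if $s\ge0$. The vector fields
\[
Y=-\pa_r,\qquad D=\pa_v+\tfrac12e^\beta s\,\pa_r,\qquad L=2e^{-\beta}D
\]
are null and future directed, with $g(L,Y)=-2$. The integral curves of $D$ are
the \emph{outgoing rays}. Let $T$ be the energy-momentum tensor, $p_\perp$ its
tangential pressure, and $\tau=T(L,Y)$. Set
\[
P=4\pi r\,T(Y,Y),\quad \Pb=4\pi r\,T(L,L),\quad Z=4\pi r\,\tau,\quad
Q=8\pi r\,p_\perp .
\]
The Einstein equations take the following form, see Appendix \ref{appA}:
\begin{gather}
\pa_r\beta=P,\qquad \pa_rm=\frac r2\,(Z+sP),\qquad
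Dm=\frac{re^\beta}{4}\,(\Pb+sZ),\label{E1}\\
\pa_vP-\pa_rJ=\frac{e^\beta}{2r}\,(Z+2Q-P),\qquad
\text{where } J=\frac{e^\beta}{2}\,(Z-sP).\label{E2}
\end{gather}

No equation of motion for the matter will be used. We only assume that, for some
constant $\kappa\ge1$,
\begin{equation}\label{H}
T(X,X)\ge0\ \text{ for all }X\in\operatorname{Span}(L,Y),\qquad
\tau\ge0,\qquad 2p_\perp\le\kappa\tau .
\end{equation}
Equivalently, $P,\Pb,Z\ge0$, $Z^2\le P\Pb$ and $Q\le\kappa Z$. If $T$ is
diagonal, with energy density $\rho$ and radial pressure $p_r$, this means
$0\le p_r\le\rho$ and $2p_\perp\le\kappa(\rho-p_r)$. For $\kappa=1$, these are
essentially the conditions under which Andr\'easson \cite{And} proved the
Buchdahl inequality for static bodies. They hold with $\kappa=1$ for every
uncharged kinetic gas and for perfect fluids with $0\le p\le\rho/3$, see Lemma
\ref{matter}. Throughout,
\[
q=1+2\kappa\ge3 .
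\]

Let $R:[0,\infty)\to[0,\infty)$ be a $C^1$ function which increases to infinity,
and let $\Sigma=\{r=R(v)\}$ be the initial hypersurface. A \emph{development}
is a solution of \eqref{E1}, \eqref{E2} in the sense of distributions, on a
relatively open set $\cQ\subset\{v\ge0,\ 0\le r\le R(v)\}$ containing $\Sigma$,
such that:
\begin{itemize}
\item[--] if $(v,r)\in\cQ$, then $\{v\}\times[r,R(v)]\subset\cQ$;
\item[--] $\beta$ and $s$ are locally Lipschitz on $\cQ$, the components of $T$
are locally bounded, $m\ge0$, and $s=1$ on the centre $\Gamma=\cQ\cap\{r=0\}$;
\item[--] $\Sigma$ is spacelike, that is $R'>\frac12e^\beta s$; moreover
$\beta=0$ on $\Sigma$, and $M=\sup_\Sigma m$ is positive and finite.
\end{itemize}
Given $0<\delta<1$, the development is \emph{$\delta$-regular} if in addition
$R(0)=0$, $s\ge\delta$ on $\Sigma$, $\Gamma$ is connected, and every outgoing ray
can be continued to the past in $\cQ$ until it meets $\Sigma\cup\Gamma$.

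These definitions record standard properties of the Cauchy problem, see
\cite{Chr2,Daf2}. In the future Cauchy development of asymptotically flat data on
$\mathbb R^3$ without antitrapped spheres, the ingoing light rays which start far
out on the initial slice sweep out a development. The condition $\beta=0$ on
$\Sigma$ normalizes $v$. If $2m/r\le1-\delta$ on the initial slice, the whole
future Cauchy development is $\delta$-regular. The regularity which we require
allows shock waves; see \cite{BL} for weak solutions of the Einstein--Euler
system in these coordinates.

\subsection{Previous results}

The Reissner--Nordstr\"om black hole contains a Cauchy horizon which issues from
timelike infinity $i^+$. In the presence of a scalar field, this null boundary
persists and the mass may blow up on it \cite{PI,Daf1}. For an uncharged massless
scalar field, which has $\tau=0$, there is no such boundary \cite{Chr1}. Deciding
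between these two pictures for a given matter model is a basic step towards
strong cosmic censorship; see \cite{Kom} for the general framework. Gases and
fluids have $\tau>0$, like the Maxwell field, and the term $\tau$ competes with
gravitational attraction. The main result for such matter is due to Dafermos and
Rendall.

\begin{theorem}[{Black holes with a light atmosphere, \cite[Theorem 1.5]{DRe}}]
\label{thmDR}
Suppose that the maximal development of spherically symmetric, asymptotically
flat Einstein--Vlasov data without antitrapped spheres contains a black hole. The
future boundary of the black hole consists of a null segment $\mathcal B_0$
issuing from the centre, possibly reduced to a point, an achronal curve
$\mathcal B_s$ on which $r=0$, and a possibly empty null segment $\mathcal{CH}^+$
issuing from $i^+$, at whose interior points $r$ has a positive limit. A causal
geodesic which enters a $C^2$ future extension accumulates on the closure of
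$\mathcal{CH}^+$ or of a nontrivial $\mathcal B_0$. Moreover, there is a
universal $\delta_0>1$ such that $\mathcal{CH}^+=\emptyset$ whenever the final
Bondi mass $M_f$ and the final radius $r_+$ of the event horizon satisfy
\begin{equation}\label{small}
2M_f\le\delta_0\,r_+ .
\end{equation}
\end{theorem}

Condition \eqref{small} says that the matter which remains outside is light
compared with the black hole. It serves to show that the event horizon is not
asymptotically extremal. The general case is left open in \cite{DRe}, where it is
also pointed out that, even under \eqref{small}, $\mathcal B_s$ might contain a
null segment issuing from $i^+$. The proof uses the conservation of the Vlasov
particle current. An obstruction to mass inflation for general matter was given
recently in \cite{TO}, under a pointwise upper bound on the density in the
trapped region.

A second question is how much matter a sphere can hold. Since proper volume
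carries the factor $s^{-1/2}$, there are initial data with arbitrarily large rest
mass or entropy for a given gravitational mass. This goes back to Zel'dovich
\cite{Zel} and to Sorkin, Wald and Zhang \cite{SWZ}. Such data violate the bound
$S\lesssim(\text{area})^{3/4}$ for the entropy of ordinary matter, which
't~Hooft \cite{tH} derived by a computation in flat space. The time symmetric
examples have a white hole in their past, and Hsu and Reeb \cite{HR} give
physical arguments that the most entropic ones cannot be assembled. We know of no
a priori estimate which excludes the formation of such states in a general
spherical evolution. Bousso \cite{Bou} conjectured that the entropy crossing a
light-sheet is at most one quarter of its initial area. This is proved in
\cite{FMW,BFM}, without symmetry, under either a nonlocal hypothesis or a bound
on the gradient of the entropy current. Such a gradient bound rules out shocks,
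as noted in \cite{HR}.

\subsection{Statement of the results}

Our first result answers the question about timelike infinity with no restriction
on the size of the data.

\begin{theorem}[No Cauchy horizon issues from timelike infinity]\label{thm1}
Consider a development which satisfies \eqref{H}, and an outgoing ray $r=r_1(v)$
which is defined for all large $v$. Then $r_1(v)$ has a limit
$r_\infty\in[0,\infty]$ as $v\to\infty$, and the following holds.
\begin{itemize}
\item[(i)] If $0<r_\infty<\infty$, this ray is the event horizon: $r$ tends to
infinity along every outgoing ray which lies outside it.
\item[(ii)] If $\kappa<3/2$, then $r_\infty\neq0$. Hence every outgoing ray
strictly inside the black hole ends at a finite advanced time.
\end{itemize}
Furthermore, every $\delta$-regular development satisfying \eqref{H} obeys
\begin{equation}\label{massbound}
m(v,r)\le M\exp\big(1+C(M/r)^q\big)\quad\text{on }\cQ\setminus\Gamma,
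\qquad C=C(\kappa,\delta).
\end{equation}
\end{theorem}

\begin{corollary}[The Einstein--Vlasov system]\label{corV}
In Theorem \ref{thmDR}, $\mathcal{CH}^+$ is always empty, and $\mathcal B_s$
contains no null segment issuing from $i^+$. In particular, the spacetime has no
$C^2$ future extension if $\mathcal B_0$ is a point.
\end{corollary}

An untrapped sphere $z=(v,r)$ in a $\delta$-regular development has two
light-sheets. The future one, $\cC^+(z)$, is the ingoing cone which starts at $z$,
continued as far as $\cQ$ allows. The past one, $\cC^-(z)$, is the outgoing cone
which ends at $z$, traced back to $\Sigma\cup\Gamma$. The absolute fluxes of a
vector field $\cJ$ through them are
\[
|\cJ|(\cC^+)=\int_{\cC^+}4\pi r^2|g(\cJ,Y)|\,dr,\qquad
|\cJ|(\cC^-)=\int_{\cC^-}4\pi r^2|g(\cJ,D)|\,dv .
\]
We consider three pointwise conditions, each for $k=L$ and $k=Y$:
\begin{align}
g(\cJ,k)^2&\le\nu^2\,\tau\,T(k,k),\label{CA}\\
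g(\cJ,k)^4&\le\sigma^4\,\tau\,T(k,k)^2,\label{CB}\\
g(\cJ,k)^2&\le\alpha^2\,T(k,k).\label{CC}
\end{align}
By Lemma \ref{matter}, \eqref{CA} holds for the rest mass current, and \eqref{CB}
holds for the entropy current of any Bose or Fermi gas, in or out of equilibrium.
Condition \eqref{CC} is the one local hypothesis of \cite{FMW} which involves no
derivative.

\begin{theorem}[Bounds on rest mass and entropy]\label{thm2}
Consider a $\delta$-regular development which satisfies \eqref{H}, and a locally
bounded, spherically symmetric vector field $\cJ$. There is $C=C(\kappa,\delta)$
such that the following holds for almost every untrapped sphere $z$, and for
every untrapped sphere if $T$ and $\cJ$ are continuous. We write $r_z$ and $m_z$
for the radius and the mass of $z$.
\begin{itemize}
\item[(i)] Under \eqref{CA}, $|\cJ|(\cC^-(z))\le C\nu\,m_z$. If moreover
$\operatorname{div}\cJ=0$, the total charge $N(z)$ of $\cJ$ enclosed by $z$
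satisfies $|N(z)|\le C\nu\,m_z$.
\item[(ii)] Under \eqref{CB}, for every $K\ge1$,
\[
|\cJ|\big(\cC^+(z)\cap\{2m\le Kr\}\big)\le C\sigma K^q\,(m_zr_z)^{3/4}.
\]
\item[(iii)] Under \eqref{CC}, and if $\kappa<3/2$, then
$|\cJ|(\cC^+(z))\le C\alpha\,r_z^2$.
\end{itemize}
\end{theorem}

\medskip\noindent
{\it Comments on Theorems \ref{thm1} and \ref{thm2}.}

\medskip\noindent
{\it 1. On the hypotheses.} The Reissner--Nordstr\"om solution satisfies the last
two conditions in \eqref{H} with $\kappa=1$. Thus the first one cannot be replaced
by the dominant energy condition. The constant in Theorem \ref{thm2} must depend
on $\delta$: for dust at rest with $s=\delta$ on $1\le r\le2$, the ratio of rest
mass to Hawking mass at $r=2$ is at least $\frac12\delta^{-1/2}$. The bound
$s\ge\delta$ itself does not persist, since black holes do form from
$\delta$-regular data \cite{AKR}. Theorem \ref{thm2}(i) shows that its consequence
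for the rest mass does persist. In particular, the configurations of Zel'dovich
do not arise from such data, and a black hole weighs at least a fixed fraction
of the rest mass which it has absorbed.

\medskip\noindent
{\it 2. The bound of 't~Hooft.} Since $2m_z\le r_z$, Theorem \ref{thm2}(ii) bounds
the entropy by a multiple of $(\text{area})^{3/4}$. The exponent is optimal, by
the scale invariance of the radiation fluid. If $\cC^+(z)$ reaches the centre
within $\{2m\le Kr\}$, the second law $\operatorname{div}\cJ\ge0$ transfers the
bound to every spacelike ball with boundary $z$.

\medskip\noindent
{\it 3. The bound of Bousso.} Let $\kappa<3/2$. If \eqref{CA} and \eqref{CC} hold
with $\nu\le2\pi r_z/C$ and $\alpha\le\pi/C$, both light-sheets of $z$ carry an
entropy of at most $\pi r_z^2$, even if $\cC^+(z)$ runs into a singularity. For
thermal radiation with $n$ polarizations at temperature $\theta$, one has
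$\nu^2=2/\theta^2$ and $\alpha^2=2\pi^2n\theta^2/45$. The two conditions thus ask
that the thermal wavelength be small compared with $r_z$ and large compared with
$\sqrt n$ Planck lengths.

\medskip\noindent
{\it 4. What is not proved.} We say nothing about the segment $\mathcal B_0$, so
strong cosmic censorship for these black holes is only reduced to a question at
the centre. We do not treat light-sheets which start from trapped spheres. We do
not claim that the constants or the threshold $3/2$ are optimal, nor that $K$ can
be removed from Theorem \ref{thm2}(ii).

\subsection{Strategy of the proof}

The argument has three parts.

\medskip\noindent
{\bf Step 1.} A nondegenerate energy.

\smallskip\noindent
The mass $m$ is the energy associated with the Kodama vector field
$e^{-\beta}\pa_v$ \cite{Kod}. By \eqref{E1}, it loses control of $P$ on ingoing
cones, and of $Z$ on outgoing cones, as $s\to0$. For linear waves on a black hole,
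Dafermos and Rodnianski \cite{DRo} remove this degeneracy by means of a
multiplier transversal to the horizon. We borrow this idea and consider the flux
$F$ associated with $r^{q-1}Y$. In our setting there is no background solution, the
region where $s$ is small is unknown, and the bulk term in the balance law for
$F$ has no sign.

\medskip\noindent
{\bf Step 2.} A maximum principle.

\smallskip\noindent
We compare $F$ with a barrier $B(r,m)$, equal to a large multiple of $m^q$ where
$s$ is small. The first condition in \eqref{H} provides a causal direction along
which $F-B$ decreases, up to the bulk term. At a point where $F-B$ is maximal,
the maximality itself forces a large blue-shift between this point and the region
where the bulk term has the wrong sign. That region is then negligible, and so
$\max_r(F-B)$ is nonincreasing in $v$.

\medskip\noindent
{\bf Step 3.} Consequences.

\smallskip\noindent
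The bound on $F$ makes $Z$ integrable along outgoing rays whose radius stays
between two positive constants. Such rays therefore separate exponentially, and
at most one of them exists for all $v$. A second energy estimate, in the trapped
region, excludes rays along which $r\to0$ as $v\to\infty$. Theorem \ref{thm2}
follows from the bound on $F$ and H\"older's inequality.

\medskip

Section \ref{sec2} constructs the flux $F$, and Section \ref{sec3} establishes
the maximum principle. Theorems \ref{thm1} and \ref{thm2} are proved in Sections
\ref{sec4} and \ref{sec5}. Condition \eqref{H} is assumed in all these sections.

\section{Reduction to a flux potential}\label{sec2}

This section collects elementary facts about the matter and the mass, and then
rewrites \eqref{E2} in terms of a Lipschitz potential.

\subsection{Matter models}

The following lemma, proved in Appendix \ref{appB}, describes the scope of our
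hypotheses.

\begin{lemma}[Fluids and gases]\label{matter}
{\rm(i)} A perfect fluid with velocity $u$ and $0\le p\le w\rho$, $w<1$, satisfies
\eqref{H} with $\kappa=\max(1,\frac{2w}{1-w})$. In particular $\kappa<3/2$ if
$w<3/7$. The current $hu$ satisfies \eqref{CA} with $\nu=(1-w^2)^{-1/2}$ if
$0\le h\le\rho$, and \eqref{CB} with $\sigma=\sigma_0(1-w)^{-1/4}$ if
$0\le h\le\sigma_0\rho^{3/4}$.

{\rm(ii)} Let $f\ge0$ be a spherically symmetric distribution of particles of mass
$m_0\ge0$ with $n$ internal states, and let
\[
T=\int\xi\otimes\xi\,f\,d\varpi,\qquad d\varpi=\frac{n\,d^3\xi}{(2\pi)^3\xi^0},
\]
where $\xi$ runs over the mass shell. Then \eqref{H} holds with $\kappa=1$, and
$m_0\int\xi f\,d\varpi$ satisfies \eqref{CA} with $\nu=1$. The Bose and Fermi
entropy currents $\int\xi\,\eta_\pm(f)\,d\varpi$, where
$\eta_\pm(f)=\pm(1\pm f)\log(1\pm f)-f\log f$ and $f\le1$ for fermions, satisfy
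\eqref{CB} with $\sigma^4=4\pi^2n/45$.
\end{lemma}

\subsection{Properties of the Hawking mass}

We shall use the following facts without further comment. Let $V=\pa_v+b\,\pa_r$
with $b$ locally Lipschitz. Its flow is locally bi-Lipschitz, with derivative
$\exp\int\pa_rb\,dv$ for almost every initial point. By Fubini's theorem, a
locally Lipschitz function $W$ satisfies $dW/dv=VW$ along almost every integral
curve. Hence an inequality $VW\le h$ which holds almost everywhere, with $h$
\emph{continuous}, can be integrated along \emph{every} integral curve, by passing
to the limit from neighbouring curves.

\begin{lemma}[Properties of $m$]\label{lemmass}
{\rm(i)} We have
\begin{equation}\label{ids}
\pa_r(re^\beta s)=e^\beta(1-rZ),\qquad \pa_r(e^\beta m)=\tfrac12re^\beta(P+Z).
\end{equation}
Moreover $\beta\le0$ and $m\le Me^{-\beta}$.

{\rm(ii)} If an outgoing ray contains a trapped sphere, all its later spheres are
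trapped.

{\rm(iii)} Let $(v,b)\in\cQ$. On the part of the ingoing ray where
$4m(v,b)\le r\le b$, we have $s\ge\frac12$ and $rP\le4\pa_rm$. In particular,
$s\ge\frac12$ and $\beta\ge-1$ wherever $r\ge4M$.
\end{lemma}

\begin{proof}
The identities \eqref{ids} follow from \eqref{E1}. The functions $\beta$ and
$e^\beta m$ are nondecreasing in $r$, and comparison with their values on $\Sigma$
gives (i). Next,
\[
Ds=\frac{e^\beta}{2}\Big(\frac{s(1-s)}{r}-sZ-\Pb\Big)\le C|s|
\]
locally in $\cQ\setminus\Gamma$, and (ii) follows from Gronwall's lemma. For (iii),
decrease $r$ starting from $b$. As long as $s>0$, the mass does not increase, so
that $2m/r\le\frac12$ while $r\ge4m(v,b)$. Thus $s\ge\frac12$ by continuity, and
\eqref{E1} gives $rP\le4\pa_rm$. With $b=R(v)$ and $r\ge4M$, we obtain
$-\beta(v,r)=\int_r^{R(v)}P\le1$.
\end{proof}

\subsection{The red-shift flux}

Multiplying \eqref{E2} by $r^q$, we find
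\begin{equation}\label{balance}
\pa_v(r^qP)-\pa_r(r^qJ)=-E,\qquad
E=\tfrac12e^\beta r^{q-1}\big[(1-qs)P+2(\kappa Z-Q)\big].
\end{equation}
The interior of $\cQ$ is simply connected. Hence there is a locally Lipschitz
function $\Phi$ on $\cQ$ such that
\[
\pa_r\Phi=r^qP,\qquad \pa_v\Phi=r^qJ+\int_r^{R(v)}E(v,x)\,dx .
\]
It is of class $C^1$ if $T$ is continuous.

A curve $\gamma=\{r=r_1(v),\ v_0\le v\le v_1\}$ in $\cQ$ is called
\emph{admissible} if it is a piece of an outgoing ray, a piece of $\Gamma$, or a
piece of a line $r=\text{const}$ on which $s<0$. On the compact set
\[
\Omega_\gamma=\{v_0\le v\le v_1,\ r_1(v)\le r\le R(v)\}\subset\cQ
\]
we define
\[
F(v,r)=F_\gamma(v,r)=\Phi(v,r)-\Phi(v_0,r_1(v_0))
-\int_{v_0}^v\int_{r_1(v')}^{R(v')}E\,dx\,dv' .
\]
This is the flux through the broken curve which follows $\gamma$ up to time $v$
and then the ingoing cone out to the radius $r$. Almost everywhere,
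\begin{equation}\label{dF}
\pa_rF=r^qP,\qquad \pa_vF=r^qJ-I,\qquad DF=\tfrac12r^qe^\beta Z-I,
\end{equation}
where $I(v,r)=\int_{r_1(v)}^rE\,dx$. By continuity, for every $v$ and all
$r_1(v)\le r'\le r\le R(v)$,
\begin{equation}\label{Fbeta}
(r')^q\big(\beta(v,r)-\beta(v,r')\big)\le F(v,r)-F(v,r')
\le r^q\big(\beta(v,r)-\beta(v,r')\big).
\end{equation}

\begin{lemma}[Flux through an admissible curve]\label{lemtheta}
The function $\Theta(v)=F(v,r_1(v))$ is nonnegative, and it vanishes if
$\gamma\subset\Gamma$. For almost every outgoing ray, and for almost every
admissible line, we have respectively
\[
\Theta(v_1)=\frac12\int_\gamma r^qe^\beta Z\,dv,\qquad
\Theta(v_1)=\int_\gamma r^qJ\,dv .
\]
If $T$ is continuous, there are no exceptional curves.
\end{lemma}

\begin{proof}
The two formulas follow from the chain rule for $\Phi$. We have $\Theta(v_0)=0$
and $|I|\le C(r-r_1(v))$. Thus $DF\ge-C(r-r_1)$ near a ray,
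$\pa_vF\ge-C(r-r_1)$ near a trapped line since $J\ge0$ there, and
$|\pa_vF|\le Cr$ near $\Gamma$. Integrating along $\gamma$ gives the first
assertion.
\end{proof}

\section{A maximum principle for the red-shift flux}\label{sec3}

Given $0<\delta<1$, we fix the constants and the barrier
\begin{equation}\label{defB}
s_*=\min\Big(\frac\delta2,\frac1{4q}\Big),\qquad
\Lambda=\frac{2^{q-1}}{s_*},\qquad
B=2\Lambda m\,\max\Big(2m,\frac r2\Big)^{q-1}.
\end{equation}
Note that
\begin{equation}\label{sizeB}
0\le B\le\Lambda K^qr^q\quad\text{wherever }2m\le Kr,\ K\ge1 .
\end{equation}
The following statement is the main estimate of the paper.

\begin{proposition}[Monotonicity of the excess flux]\label{propmono}
Let $\gamma$ be admissible, and assume that $s\ge\delta$ on
$\Sigma\cap\Omega_\gamma$. Let $W=F_\gamma-B$. Then
\[
\mu(v)=\max_{r_1(v)\le r\le R(v)}W(v,r)
\]
is nonincreasing on $[v_0,v_1]$.
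\end{proposition}

Its proof combines a transport inequality, Lemma \ref{lemtransport}, with a sign
condition at the maximum, Lemma \ref{lemsign}.

\subsection{A transport inequality}

Since $Q\le\kappa Z$ and $e^\beta P=\pa_re^\beta$, we have almost everywhere
\begin{equation}\label{I0}
I(v,r)\ge I_0(v,r):=\frac12\int_{r_1(v)}^rx^{q-1}\big(1-qs(v,x)\big)\,
\pa_xe^{\beta(v,x)}\,dx .
\end{equation}
The function $I_0$ is defined everywhere and is continuous on $\Omega_\gamma$.
Indeed, $s$ is continuous, while $\pa_xe^{\beta(v,\cdot)}$ is bounded and depends
continuously on $v$ in the weak-$*$ topology.

\begin{lemma}[Transport inequality]\label{lemtransport}
There is a locally Lipschitz function $\omega=\omega(s)\ge0$, vanishing for
$s\ge s_*$, such that $V=D-\frac12e^\beta\omega\,\pa_r$ satisfies
\begin{equation}\label{VW}
VW\le-I_0\quad\text{a.e. in }\Omega_\gamma .
\end{equation}
Moreover $\pa_rW\le0$ almost everywhere in $\{s\ge s_*\}$.
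\end{lemma}

\begin{proof}
Let $\lambda=\pa_mB/(2r^{q-1})$, that is
\[
\lambda=q\Lambda(1-s)^{q-1}\ \text{ for }s\le\tfrac12,\qquad
\lambda=2^{1-q}\Lambda\ \text{ for }s>\tfrac12 .
\]
In both cases $\lambda\ge1/s_*$. As a function of $(r,m)$, $B$ does not depend on
$r$ where $s<\frac12$. Where $s>\frac12$, it is nondecreasing in $r$, and $Dr>0$.
On the set $\{s=\frac12\}$, the two expressions for $B$ have the same gradient in
$(v,r)$ almost everywhere. Therefore \eqref{E1} and \eqref{dF} give
\begin{align}
\pa_rW&\le r^q\big[(1-\lambda s)P-\lambda Z\big],\label{Wr}\\
DW+I&\le\tfrac12r^qe^\beta\big[(1-\lambda s)Z-\lambda\Pb\big],\label{DW}
\end{align}
with equality in both where $s<\frac12$.

Set $\omega=(\lambda^{-1}-s)_+$. It vanishes for $s\ge s_*$, and so it is locally
Lipschitz. Where $\omega=0$, we have $\lambda s\ge1$, and the right-hand sides of
\eqref{Wr} and \eqref{DW} are nonpositive. Where $\omega>0$, we have $s<\frac12$
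and $1-\lambda s=\lambda\omega$. Then
\[
VW+I=-\tfrac12\lambda r^qe^\beta\big(\Pb-2\omega Z+\omega^2P\big)\le0,
\]
because the last bracket equals $4\pi r\,T(L-\omega Y,L-\omega Y)$. Together with
\eqref{I0}, this proves the lemma.
\end{proof}

\subsection{Sign of the bulk term at a maximum}

The integrand in $I_0$ is negative where $s>1/q$. We show that, seen from a
maximum point, this region carries too little of the measure $de^\beta$ to matter.

\begin{lemma}[Positivity of the bulk term]\label{lemsign}
If $W(v,r)=\mu(v)$ and $s(v,r)\le s_*$, then $I_0(v,r)\ge0$.
\end{lemma}

\begin{proof}
We omit $v$ from the notation. If $s\le\frac1{2q}$ on $[r_1,r]$, the integrand in
\eqref{I0} is nonnegative. Otherwise, let $x_0$ be the largest point of $[r_1,r]$
at which $s=\frac1{2q}$. Then $s\le\frac1{2q}$ on $[x_0,r]$. By \eqref{defB},
\[
B(r)\ge\Lambda r^q\Big(1-\frac1{4q}\Big)^q\ge\frac34\Lambda r^q,\qquad
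B(x_0)\le\Lambda r^qe^{-1/2}\le\frac58\Lambda r^q .
\]
From $W(x_0)\le W(r)$ and \eqref{Fbeta} we deduce
\[
r^q\big(\beta(r)-\beta(x_0)\big)\ge F(r)-F(x_0)\ge B(r)-B(x_0)
\ge\frac\Lambda8\,r^q .
\]
Since $\Lambda\ge16q$, this implies $e^{\beta(r)}\ge2q\,e^{\beta(x_0)}$.

Now $\pa_xe^\beta\ge0$. The weight $x^{q-1}(1-qs)$ is at least
$\frac12x_0^{q-1}$ on $[x_0,r]$. It is at least $-(q-1)x_0^{q-1}$ on $[r_1,x_0]$,
because $s\le1$. Hence
\[
2I_0\ge x_0^{q-1}\Big[\frac12\big(e^{\beta(r)}-e^{\beta(x_0)}\big)
-(q-1)e^{\beta(x_0)}\Big]\ge\frac12x_0^{q-1}e^{\beta(x_0)}\ge0 .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{propmono}}

The function $\mu$ is continuous. It is therefore enough to prove that, for each
$v\in(v_0,v_1]$,
\begin{equation}\label{dini}
\mu(v)\le\mu(v-h)+o(h)\quad\text{as }h\downarrow0 .
\end{equation}
Observe that $r_1(v)<R(v)$; for a ray, this holds because $\Sigma$ is spacelike.

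\step{Step 1. Location of the maximum.}
Let $r_*$ be the smallest point at which $W(v,\cdot)$ is maximal. If $r_*=0$, then
$\gamma\subset\Gamma$. In this case $W=0$ on $\gamma$, so that
$\mu(v)=0\le\mu(v-h)$. We may thus assume $r_*>0$, and we claim that
\begin{equation}\label{claim}
r_*<R(v)\quad\text{and}\quad I_0(v,r_*)\ge0 .
\end{equation}
If $s(v,r_*)\le s_*$, this follows from $s\ge\delta>s_*$ on $\Sigma$ and from Lemma
\ref{lemsign}. If $s(v,r_*)>s_*$, then $W(v,\cdot)$ is nonincreasing near $r_*$ by
Lemma \ref{lemtransport}. The minimality of $r_*$ forces $r_*=r_1(v)$, and
\eqref{claim} holds again.

\step{Step 2. Backward transport.}
Let $r=y(v')$ be the integral curve of $V$ with $y(v)=r_*$. For $v'\le v$ close to
$v$, it stays in $\Omega_\gamma$, and so do the curves which start slightly to its
right. This is clear if $r_*>r_1(v)$. If $r_*=r_1(v)$, it follows from the
comparison principle: the radial speed $\frac12e^\beta(s-\omega)$ of $V$ is at most
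that of the outgoing rays, and it is negative near a trapped line. We may therefore
integrate \eqref{VW} along this curve:
\[
\mu(v)=W(v,r_*)\le W(v-h,y(v-h))-\int_{v-h}^vI_0(v',y(v'))\,dv' .
\]
The continuity of $I_0$ and \eqref{claim} yield \eqref{dini}. \qed

\begin{corollary}[Uniform flux bound]\label{corflux}
In a $\delta$-regular development, $0\le F_\gamma\le B$ on $\Omega_\gamma$ for
every outgoing ray $\gamma$ which starts on $\Sigma\cup\Gamma$.
\end{corollary}

\begin{proof}
The lower bound follows from Lemma \ref{lemtheta} and $\pa_rF\ge0$. If $\gamma$
starts on $\Sigma$, the initial slice of $\Omega_\gamma$ is a point at which $F=0$,
and so $\mu\le\mu(v_0)\le0$. The same applies to $\Gamma$, which starts at
$(0,0)\in\Sigma$. If $\gamma$ starts at $(v_0,0)\in\Gamma$, then
$F_\gamma(v_0,\cdot)=F_\Gamma(v_0,\cdot)$ by Lemma \ref{lemtheta}, and again
$\mu(v_0)\le0$.
\end{proof}

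\section{The black hole near timelike infinity}\label{sec4}

In this section, positive constants $c,C$ may depend on the solution but not on
$v$. For a curve defined on $[v_0,\infty)$, we apply the preceding results on each
interval $[v_0,v_1]$.

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\gamma$ be the ray $r=r_1(v)$. By Lemma \ref{lemmass}(ii), $r_1$ is either
nondecreasing or eventually decreasing. Hence $r_\infty$ exists. We assume from now
on that it is finite.

\step{Step 1. Bounds which are uniform in $v$.}
Take any $a\ge4M$ with $a\ge\sup r_1$, and then $v_0$ so large that $R(v_0)>a$ and
$r_1(v_0)>0$. For $v\ge v_0$ we have $s\ge\frac12$ on $\Sigma$ and on $\{r=a\}$.
We apply Proposition \ref{propmono} with $\delta=\frac12$ to an admissible curve
$\gamma'\subset\{v\ge v_0,\ r\le a\}$ with initial point $(v',r')$. Using
\eqref{sizeB}, we find that at the points of $\Omega_{\gamma'}$ with $r\le a$,
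\begin{equation}\label{unif}
0\le F_{\gamma'}(v,r)\le F_{\gamma'}(v,a)
\le\Lambda a^q+\Phi(v',R(v'))-\Phi(v',r').
\end{equation}
For $\gamma'=\gamma$, this combines with \eqref{Fbeta} and Lemma
\ref{lemmass}(iii) to give
\begin{equation}\label{betalow}
-1-Cr^{-q}\le\beta\le0\quad\text{in }\Omega_\gamma .
\end{equation}

\step{Step 2. Exponential separation of rays and proof of {\rm(i)}.}
Assume $r_\infty>0$, and let $r_2(v)>r_1(v)$ be another ray. It remains between
$\gamma$ and $\Sigma$, so it exists for all large $v$ and has a limit. Suppose that
this limit is finite. We choose $a\ge\sup r_2$ in Step 1, so that
$c\le r_1<r_2\le a$ on $[v_0,\infty)$.

For $r_1(v_0)\le x\le r_2(v_0)$, let $r=\psi(v,x)$ be the ray through $(v_0,x)$. By
\eqref{unif} and Lemma \ref{lemtheta}, along almost every such ray,
\[
\int_{v_0}^\infty e^\beta Z\,dv\le C,
\]
with $C$ independent of $x$. From \eqref{ids},
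\[
\pa_r\Big(\frac{e^\beta s}{2}\Big)
=\frac{e^\beta}{2r}-\frac{Dr}{r}-\frac{e^\beta Z}{2}.
\]
Consequently, by \eqref{betalow}, for almost every $x$,
\[
\pa_x\psi(v,x)=\frac{x}{\psi(v,x)}
\exp\int_{v_0}^v\Big(\frac{e^\beta}{2r}-\frac{e^\beta Z}{2}\Big)dv'
\ge c\,e^{c(v-v_0)} .
\]
Integrating in $x$, we get $r_2(v)-r_1(v)\to\infty$, a contradiction. This proves
(i).

\step{Step 3. Flux through a trapped line.}
We turn to (ii), and suppose that $\kappa<3/2$ and $r_\infty=0$. Every point of
$\Omega_\gamma$ with $r<r_1(v_0)$ is trapped. Indeed, the ray through this point,
followed to the past, remains in $\Omega_\gamma$ until it meets $\{v=v_0\}$ or
$\Sigma$, where $r\ge r_1(v_0)$. So $s<0$ somewhere on the way, and Lemma
\ref{lemmass}(ii) applies.

In the trapped region we have $J=\frac12e^\beta(Z+|s|P)$, and we set
$\Jb=\frac12e^\beta(Z+\Pb/|s|)$. Both are nonnegative. Equations \eqref{E1} give
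\begin{equation}\label{logs}
\pa_v\log|s|=\Jb-J,\qquad
\pa_r\log|s|=\frac{Z}{|s|}-P-\frac1r-\frac1{r|s|}.
\end{equation}
For $0<r_0<r_1(v_0)$, the ray $\gamma$ crosses $\{r=r_0\}$ at a single time $v_2$,
and the half-line $\{r=r_0,\ v\ge v_2\}$ is admissible. By \eqref{unif} and Lemma
\ref{lemtheta}, $J$ is integrable along it for almost every $r_0$. Moreover $|s|$
is bounded above on it, by $m\le Me^{-\beta}$ and \eqref{betalow}. The first
identity in \eqref{logs} then shows that, for almost every $r_0$,
\begin{equation}\label{lineflux}
\int_{v_2}^\infty(J+\Jb)(v,r_0)\,dv<\infty .
\end{equation}

\step{Step 4. An energy estimate down to $r=0$.}
We now use $r$ as a time function, in the manner of the energy estimates for
cosmological solutions in \cite{ARR}. Equating the mixed distributional
derivatives of $\log|s|$ in \eqref{logs}, and using \eqref{E2}, we obtain
\[
\pa_v\Big(\frac Z{|s|}\Big)-\pa_r\Jb
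=\pa_vP-\pa_rJ-\frac{\Jb-J}{r|s|}
=\frac{e^\beta}{2r}\Big(Z+2Q-\frac{\Pb}{s^2}\Big).
\]
We add this to \eqref{E2} and multiply by $r^2$. With
$\mathcal P=r^2(P+Z/|s|)$ and $\mathcal G=r^2(J+\Jb)$, the result is
\begin{align}
\pa_v\mathcal P-\pa_r\mathcal G
&\le re^\beta(Z+2Q)-re^\beta\Big(2Z+|s|P+\frac{\Pb}{|s|}\Big)\notag\\
&\le-(3-2\kappa)\,re^\beta Z,\label{second}
\end{align}
where we used $|s|P+\Pb/|s|\ge2(P\Pb)^{1/2}\ge2Z$.

Integrate \eqref{second} over $\{v_2\le v\le v_3,\ r_1(v)\le r\le r_0\}$. The
boundary terms on $\{v=v_3\}$ and on the ray have a favourable sign, since
\[
\mathcal P\ge0,\qquad \mathcal G+\tfrac12e^\beta s\,\mathcal P=r^2\Jb\ge0 .
\]
If $T$ is only bounded, we do this for almost every $r_0$ and $v_3$ and almost
every ray slightly outside $\gamma$, and then let this ray tend to $\gamma$. Sending
$v_3\to\infty$ and using \eqref{lineflux}, we find an $r_0$ for which
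\begin{equation}\label{bulk}
(3-2\kappa)\int_{v_2}^\infty\int_{r_1(v)}^{r_0}re^\beta Z\,dr\,dv
\le\int_{v_2}^\infty\mathcal G(v,r_0)\,dv<\infty .
\end{equation}

\step{Step 5. Proof of {\rm(ii)}.}
By \eqref{ids} and $s(v,r_0)<0$, for almost every $v\ge v_2$,
\[
\frac{d}{dv}\,r_1^2=(re^\beta s)(v,r_1(v))
\le-\int_{r_1(v)}^{r_0}e^\beta\,dr+\int_{r_1(v)}^{r_0}re^\beta Z\,dr .
\]
The last term is integrable in $v$ by \eqref{bulk}. For large $v$ we have
$r_1(v)<r_0/2$, so the first integral is at least $c$ by \eqref{betalow}. Thus
$r_1^2\to-\infty$, which is absurd. This proves (ii).

\step{Step 6. Proof of \eqref{massbound}.}
Let the development be $\delta$-regular, let $(v,r)\in\cQ\setminus\Gamma$, and set
$b=\min(R(v),4M)$. By Lemma \ref{lemmass}(iii), the sphere $(v,b)$ is untrapped and
$\beta\ge-1$ on $\{v\}\times[b,R(v)]$. If $r<b$, we apply Corollary \ref{corflux} to
the ray through $(v,r)$. With \eqref{Fbeta} and \eqref{sizeB}, it gives
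$\beta(v,b)-\beta(v,r)\le\Lambda(b/r)^q$. In all cases
$-\beta(v,r)\le1+\Lambda(4M/r)^q$, and \eqref{massbound} follows from
$m\le Me^{-\beta}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corV}]
Vlasov matter satisfies \eqref{H} with $\kappa=1$. An interior point of a null
boundary segment issuing from $i^+$ would be the end point of an outgoing ray
strictly inside the black hole. This ray would meet all the ingoing rays which
start far enough out on the initial slice, and so it would be defined for all large
$v$. This contradicts Theorem \ref{thm1}. The statement about extensions then
follows from Theorem \ref{thmDR}.
\end{proof}

\section{Bounds on the rest mass and the entropy}\label{sec5}

Here the development is $\delta$-regular, and constants depend on $\kappa$ and
$\delta$ only. We discard a null set of spheres $z$, so that \eqref{E1}, the
pointwise hypotheses and the formula for rays in Lemma \ref{lemtheta} can be used
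along $\cC^\pm(z)$. Nothing is discarded if $T$ and $\cJ$ are continuous. We set
$a_j=2^{2-j}m_z$ for $j\ge0$, so that $\sum_ja_j=8m_z$.

\begin{proof}[Proof of Theorem \ref{thm2}]
The weight $r^q$ in Corollary \ref{corflux} will be removed by a dyadic
decomposition.

\step{Step 1. The past light-sheet.}
By Lemma \ref{lemmass}(ii), $\cC^-=\cC^-(z)$ is untrapped. Hence $r$ and $m$ are
nondecreasing along it, and \eqref{E1} gives
\begin{equation}\label{out1}
\frac12\int_{\cC^-}re^\beta\Pb\,dv\le2m_z .
\end{equation}
Where $r>4m_z$, we have $s\ge\frac12$, and so $\frac12re^\beta Z\le4Dm$. On the part
where $a_j/2<r\le a_j$, Lemma \ref{lemtheta}, Corollary \ref{corflux} and
\eqref{sizeB} bound the integral of $\frac12re^\beta Z$ by
$(a_j/2)^{1-q}\Lambda a_j^q=2^{q-1}\Lambda a_j$. Summing over $j$,
\begin{equation}\label{out2}
\frac12\int_{\cC^-}re^\beta Z\,dv\le(4+2^{q+2}\Lambda)\,m_z .
\end{equation}
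Condition \eqref{CA} reads
\begin{equation}\label{CAbis}
4\pi r^2|g(\cJ,D)|\le\tfrac12\nu re^\beta(Z\Pb)^{1/2},\qquad
4\pi r^2|g(\cJ,Y)|\le\nu r(ZP)^{1/2}.
\end{equation}
The Cauchy--Schwarz inequality, \eqref{out1} and \eqref{out2} now yield
$|\cJ|(\cC^-)\le C\nu m_z$.

\step{Step 2. The enclosed charge.}
If $\operatorname{div}\cJ=0$, the enclosed charge is the locally Lipschitz function
$N$ determined by
\[
\pa_rN=-4\pi r^2g(\cJ,Y),\qquad DN=-4\pi r^2g(\cJ,D),\qquad N|_\Gamma=0 .
\]
Where $s>0$, \eqref{CAbis} and \eqref{E1} imply $|\pa_rN|\le\nu s^{-1/2}\pa_rm$ and
$|DN|\le\nu s^{-1/2}Dm$. The tangent to $\Sigma$ is a positive combination of $D$
and $\pa_r$. Therefore $|N|\le\nu\delta^{-1/2}m$ on $\Sigma\cup\Gamma$. In
particular, $|N|\le\nu\delta^{-1/2}m_z$ at the initial point of $\cC^-$. Adding the
flux through $\cC^-$ completes the proof of (i).

\step{Step 3. The future light-sheet.}
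We parametrize $\cC^+=\cC^+(z)$ by $r$. Applying Corollary \ref{corflux} to the rays
through its points, we get, for every point of $\cC^+$ with radius $b$,
\begin{equation}\label{in0}
\int_{\cC^+\cap\{r\le b\}}r^qP\,dr\le B(b).
\end{equation}
Let $U=\cC^+\cap\{2m\le Kr\}$. If $U\cap(a_j/2,a_j]$ is not empty, we take for $b$
its largest point. By \eqref{in0} and \eqref{sizeB}, the integral of $rP$ over this
set is at most $2^{q-1}\Lambda K^qa_j$. The part $r>4m_z$ contributes at most $4m_z$,
by Lemma \ref{lemmass}(iii). Hence
\begin{equation}\label{in1}
\int_UrP\,dr\le CK^qm_z .
\end{equation}
The nonnegative function $\min(2m,Kr)$ has derivative $2\pa_rm$ almost everywhere on
$U$, and derivative $K$ outside $U$. So $\int_U2\pa_rm\,dr\le2m_z$. On $U$ we have
$rZ=2\pa_rm-rsP\le2\pa_rm+KrP$, and therefore
\begin{equation}\label{in2}
\int_UrZ\,dr\le CK^{q+1}m_z .
\end{equation}
Under \eqref{CB}, we have
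$4\pi r^2|g(\cJ,Y)|\le\sigma(4\pi r^2)^{1/4}(rZ)^{1/4}(rP)^{1/2}$. By H\"older's
inequality, \eqref{in1} and \eqref{in2},
\[
|\cJ|(U)\le\sigma\Big(\frac{4\pi r_z^3}{3}\Big)^{1/4}
\Big(\int_UrZ\Big)^{1/4}\Big(\int_UrP\Big)^{1/2}
\le C\sigma K^{(3q+1)/4}(m_zr_z)^{3/4},
\]
which proves (ii).

Finally, assume \eqref{CC} and $\kappa<3/2$, that is $q<4$. Then
$4\pi r^2|g(\cJ,Y)|\le\alpha(4\pi r^3P)^{1/2}$. Using \eqref{in0} with $b=r_z$, we
obtain
\[
|\cJ|(\cC^+)\le\alpha\Big(4\pi\int_0^{r_z}r^{3-q}dr\Big)^{1/2}
\big(\Lambda r_z^q\big)^{1/2}
=\alpha\Big(\frac{4\pi\Lambda}{4-q}\Big)^{1/2}r_z^2 .
\]
This is (iii).
\end{proof}

\appendix

\section{Derivation of the field equations}\label{appA}

We compute for smooth metrics. For Lipschitz metrics, \eqref{E1} and \eqref{E2} are
our definition of a solution. Let $\bar g$ be the metric of the $(v,r)$ plane,
$\nabla$ its connection and $\mathcal K$ its Gauss curvature. The radial and angular
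parts of the Einstein equations are
\[
\nabla^2r=\frac m{r^2}\,\bar g-4\pi r\,(T+\tau\bar g),\qquad
\mathcal K=\frac{2m}{r^3}-\frac{Z+Q}{r}.
\]
Since $\nabla_{\pa_r}\pa_r=(\pa_r\beta)\,\pa_r$, the $(Y,Y)$ component of the first
equation is $\pa_r\beta=P$. Differentiating $m=\frac r2(1-|\nabla r|^2)$ gives
$dm=4\pi r^2(T+\tau\bar g)(\nabla r,\cdot)$. As $\nabla r=\frac12(L-sY)$, we obtain the
other two equations in \eqref{E1}. Next, $\nabla Y=\vartheta\otimes Y$, where
\[
\vartheta_r=P,\qquad
\vartheta_v=-\tfrac12e^{-\beta}\pa_r(e^{2\beta}s)=J-\frac{e^\beta m}{r^2}.
\]
The curvature is given by $e^\beta\mathcal K=\pa_r\vartheta_v-\pa_v\vartheta_r$. By the
second identity in \eqref{ids}, the angular equation becomes
\[
\pa_rJ-\pa_vP-\frac{e^\beta}{2r}(P+Z)=-\frac{e^\beta}{r}(Z+Q),
\]
which is \eqref{E2}.

\section{Proof of Lemma \ref{matter}}\label{appB}

\step{Step 1. Fluids.}
Let $e_1$ be a unit radial vector orthogonal to $u$. For radial $X$, we have
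$T(X,X)=\rho\,g(X,u)^2+p\,g(X,e_1)^2\ge0$. Moreover $\tau=\rho-p$, $p_\perp=p$, and
$T(k,k)=(\rho+p)\,g(u,k)^2$ for null $k$. The assertions follow from
\[
2p\le\frac{2w}{1-w}(\rho-p),\quad \rho^2-p^2\ge(1-w^2)\rho^2,\quad
(\rho-p)(\rho+p)^2\ge(1-w)\rho^3 .
\]

\step{Step 2. Gases.}
Clearly $T(X,X)\ge0$ for every $X$. If $\xi_\perp$ is the angular part of $\xi$, the
mass shell relation reads $g(\xi,L)\,g(\xi,Y)=m_0^2+|\xi_\perp|^2$. Hence
\[
\tau=\int(m_0^2+|\xi_\perp|^2)f\,d\varpi,\qquad
2p_\perp=\int|\xi_\perp|^2f\,d\varpi .
\]
This gives \eqref{H} with $\kappa=1$, and \eqref{CA} follows from the
Cauchy--Schwarz inequality.

Let $\cJ$ be the entropy current. For all $t>0$, we have the Gibbs inequality
\[
0\le\eta_\pm(f)\le\eta_+(f)\le tf-\log(1-e^{-t}).
\]
We use it with $t=-g(\xi,X)$, where $X=aY+bL$ and $a,b>0$, so that
$|X|^2:=-g(X,X)=4ab$ and $|g(X,Y)|=2b$. We integrate the logarithmic term in the
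rest frame of $X$, where $t\ge|X|\,|\vec\xi\,|$, using
$-(2\pi)^{-3}\int\log(1-e^{-|\vec\xi\,|})\,d^3\xi=\pi^2/90$. This yields
\[
|g(\cJ,Y)|\le T(X,Y)+\frac{n\pi^2}{90}\,\frac{|g(X,Y)|}{|X|^4}
=a\,T(Y,Y)+b\,\tau+\frac{n\pi^2}{720\,a^2b}.
\]
The infimum over $a,b>0$ equals $(4\pi^2n/45)^{1/4}\,\tau^{1/4}\,T(Y,Y)^{1/2}$.
Exchanging $L$ and $Y$ completes the proof of \eqref{CB}. \qed

\end{document}
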